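# The price of noise in invertible low-divergence coding, and the sharp form of Talagrand's Gaussian convolution inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schulte, Amjad, Wiegart and Kramer showed that a randomized encoder can turn a message into a string that is decodable and has vanishing divergence from an i.i.d. law. We prove that this is impossible once the string passes through Gaussian noise, or through any finite channel with positive transition probabilities. Sending $k$ nats then forces divergence of order $\sqrt k$, for every block length and every randomized encoder. Restoring vanishing divergence takes a secret key of order $\sqrt{k\log k}$. For the Gaussian channel with long blocks we find the exact asymptotic trade-off between error, detectability and key length.

The converses follow from a new dimension-free bound on the slope of the Neyman–Pearson curve of a noisy distribution. This bound also gives the optimal leading constant in Talagrand's convolution inequality on Gaussian space, and extends that inequality to all finite product spaces.

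## 1. The problem and the results

Logarithms are natural. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^n$. Put
$$\psi(y)=\int_{-\infty}^y\Phi=y\Phi(y)+\varphi(y).$$

### 1.1 Model

A message is uniform on $K=e^k$ values. An independent key, shared by sender and receiver, is uniform on $L=e^\ell$ values. The code is *keyless* if $L=1$.

The encoder maps message and key to an input string of length $n$. It may use unlimited private randomness. The receiver decodes from the channel output and the key, with average error probability $\varepsilon$.

A warden sees the same output but not the key, and tests its law $P$ against an innocent product law $Q$. Detectability is measured by
$$\delta=\sup_A|P(A)-Q(A)|\qquad\text{or}\qquad D=D(P\|Q).$$

We treat two classes of memoryless channels.

* **(G)** $Y=X+\sigma Z$, where $Z$ is standard Gaussian and $0<\sigma\le1$, with $Q=\gamma_n$. The innocent input law is $P_X=N(0,1-\sigma^2)$. For $\sigma=1$ the innocent input is silence, which is the setting of covert communication [5].
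* **(F)** The alphabets are finite and $W(y|x)\ge w>0$ for all $x,y$. Here $Q$ is the output law of i.i.d. inputs from some $P_X$ with $I(X;Y)>0$.

Let $I_0$ and $V$ be the mean and variance of the single-letter information density under $P_X$.

### 1.2 Previous work on the coding problem

Without noise, the divergence of the best one-to-one encoder grows logarithmically in $n$ in general [2]. Schulte, Amjad, Wiegart and Kramer [1], motivated by stealth, showed that private randomness removes this loss. At every rate below the entropy they obtain keyless codes with $\varepsilon=0$ and exponentially small $D$.

With noise, keyless stealthy or covert communication is known to be possible when the receiver has a strict advantage over the warden [3, 4, 6]. The lower bound on key length in [6] is first order, and it vanishes when the two see the same channel. For deterministic codes near capacity, upper bounds on $D$ appear in [7, 8].

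To my knowledge, it was not known whether private randomness can remove the loss when receiver and warden see the same noisy string.

### 1.3 Coding theorems

**Theorem 1 (exact law for Gaussian noise).** Consider (G) with $k\to\infty$, and put
$$s=\sigma\sqrt{2k}.$$
Assume $n/k\to\infty$ if $\sigma<1$, and $n/k^2\to\infty$ if $\sigma=1$.

**(a)** Fix $\varepsilon_0\in(0,1)$ and $\lambda\ge0$. Let $z=\Phi^{-1}(1-\varepsilon_0)$ and $\ell=(\lambda+o(1))s$. Over all codes with $\varepsilon\le\varepsilon_0$,
$$\inf\delta=\Phi(z-\lambda)+o(1),\qquad \inf D=\big(\psi(z-\lambda)+o(1)\big)\,s .$$
A single sequence of codes attains both.

**(b)** There are codes with $\varepsilon\to0$, $D\to0$ and $\ell=(1+o(1))\,s\sqrt{\log k}$. Conversely, if $D$ is bounded and $\varepsilon$ is bounded away from 1, then $\ell\ge(1-o(1))\,s\sqrt{\log k}$.

All the lower bounds hold without any assumption on $n$.

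**Theorem 2 (all positive channels and all rates).** Put $S=1/\sigma$ for (G) and $S=2w^{-3/2}$ for (F).

**(a)** For arbitrary block lengths, the lower bounds of Theorem 1 hold with $s=\sqrt{2k}/S$.

**(b)** If $\limsup k/n<I_0$, the upper bounds of Theorem 1 hold with $s=\sqrt{kV/I_0}$.

**(c)** Keyless codes satisfy $\varepsilon+\delta\ge1-O(S\log k/\sqrt k)$ as $k\to\infty$. A keyless code for a single bit with $\delta\le1/8$ has $\varepsilon\ge\frac12\Phi(-6S/5)$, whatever its length.

Thus, at every fixed rate in $(0,I_0)$ and fixed error level, the least keyless divergence is $\Theta(\sqrt n)$. The least key length that restores vanishing error and divergence is $\Theta(\sqrt{n\log n})$. Theorem 2(b) is standard random coding. The new parts are the converses and the Gaussian construction that matches them.

Here is the mechanism. Reliability forces the log-likelihood ratio between a message's output law and $Q$ to exceed $k$. Stealth forces it to stay below $k+\ell$. In the noiseless scheme of [1] this log-likelihood ratio is essentially constant. We show that noise spreads it over a range of order $\sqrt k$, for every input law.

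### 1.4 The slope inequality

For equivalent probability measures $P$ and $Q$, define the Neyman–Pearson curve
$$\alpha(\beta)=\max\{\mathbb E_Pg:\ 0\le g\le1,\ \mathbb E_Qg\le\beta\}.$$
Say that $(P,Q)$ *has slope at most $S$* if $y\mapsto\Phi^{-1}(\alpha(\Phi(y)))$ is $S$-Lipschitz on $\mathbb R$.

**Theorem 3.** The following hold in every dimension $n$.

**(a)** If $P$ is any mixture of the laws $N(x,\sigma^2\mathrm{Id})$ with $0<\sigma\le1$, then $(P,\gamma_n)$ has slope at most $1/\sigma$. This constant is optimal.

**(b)** Let $\mathcal Y$ be finite with $|\mathcal Y|\ge2$. Let $Q$ be a product measure on $\mathcal Y^n$ and $P$ any mixture of product measures. Suppose every one-dimensional factor of these product measures gives each letter probability at least $w>0$. Then $(P,Q)$ has slope at most $2w^{-3/2}$.

**Corollary 4.** If $(P,Q)$ has slope at most $S$, then for $\eta>S$,
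$$Q\Big(\frac{dP}{dQ}\ge\eta\Big)\le\Phi\Big(-\sqrt{2\log(\eta/S)}\Big).$$
In particular, let $T_\rho$ be the Ornstein–Uhlenbeck operator with $0<\rho<1$, and put $\sigma^2=1-\rho^2$. If $h\ge0$, $\int h\,d\gamma_n=1$ and $\eta>1/\sigma$, then
$$\gamma_n(T_\rho h\ge\eta)\le\Phi\Big(-\sqrt{2\log(\sigma\eta)}\Big)\sim\frac{1}{2\sqrt{\pi(1-\rho^2)}\;\eta\sqrt{\log\eta}}.\tag{1}$$
As $\eta\to\infty$, the supremum of the left side over $h$ is asymptotic to this bound.

Talagrand [9] conjectured a tail bound $C_\rho/(\eta\sqrt{\log\eta})$ on the uniform Boolean cube. The Gaussian version was proved by Eldan and Lee [10] up to a $\sqrt{\log\log\eta}$ factor, and in full by Lehec [11]. The Boolean version was proved by Chen [12] up to iterated logarithms, and in full by Lu, Guo and Fang [13].

The best constants I know are Shaposhnikov's [14], obtained by a martingale argument. His Gaussian constant is $[2(1-\rho^2)]^{-1/2}$, which is $\sqrt{2\pi}$ times the optimal leading constant in (1).

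Gozlan, Madiman, Roberto and Samson [15] proved the sharp bound for log-convex densities, a result they also credit to van Handel. They observed that a bound of the form (1) would follow from a rearrangement property, but that this property fails in general.

Theorem 3 controls the whole Neyman–Pearson curve. This is what yields the Gaussian profile in Theorem 1(a) and the factor $\sqrt{\log k}$ in Theorem 1(b). Theorem 3(b) also gives Talagrand's inequality on every finite product space. For the operator that resamples each coordinate with probability $1-\rho$, take $w=(1-\rho)q_{\min}$, where $q_{\min}$ is the least letter probability.

**Ideas used.** Adapted perturbations entered this subject with [10], and conditioning on the clean input with [12]. A martingale approach to the tail bound appears in [14]. Itô calculus with the Gaussian isoperimetric function comes from [16]. The letter-overwriting step resembles the control processes of [17].

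## 2. The differential form, and proof of Corollary 4

Let $\mathcal I=\varphi\circ\Phi^{-1}$, with $\mathcal I(0)=\mathcal I(1)=0$. This function is concave, symmetric about $1/2$, and satisfies $\mathcal I''=-1/\mathcal I$.

Write $f=dP/dQ$. By the Neyman–Pearson lemma, $\alpha$ is concave and $\alpha'$ is the decreasing rearrangement of $f$ under $Q$. By the chain rule, slope at most $S$ is equivalent to
$$\alpha'(\beta)\,\mathcal I(\beta)\le S\,\mathcal I(\alpha(\beta))\quad\text{for almost every }\beta\in(0,1).\tag{2}$$

*Proof of Corollary 4.* For almost every $\beta<Q(f\ge\eta)$ we have $\alpha'(\beta)\ge\eta$. By (2) and continuity, all $\beta\le Q(f\ge\eta)$ satisfy
$$\mathcal I(\beta)\le S\varphi(0)/\eta=\varphi\Big(\sqrt{2\log(\eta/S)}\Big).$$
Since $\mathcal I$ is strictly increasing on $[0,1/2]$, the first claim follows.

The measure $(T_\rho h)\gamma_n$ is a mixture of the laws $N(\rho x,\sigma^2\mathrm{Id})$, so Theorem 3(a) gives (1).

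For sharpness it suffices to take $n=1$. Put $m=\sqrt{2\log(\sigma\eta)}$ and let $h\gamma_1$ tend to the point mass at $m/\rho$. Then $T_\rho h$ tends pointwise to $f=dN(m,\sigma^2)/d\gamma_1$, and
$$\{f>\eta\}=\Big(m,\ m\,\frac{1+\sigma^2}{1-\sigma^2}\Big).$$
This interval has Gaussian measure $(1-o(1))\Phi(-m)$. Fatou's lemma finishes the proof. ∎

The same example shows that the slope $1/\sigma$ cannot be lowered when $\sigma<1$. When $\sigma=1$, a translate of $\gamma_n$ has slope exactly 1.

## 3. Proof of Theorem 3(a)

Replacing $P$ by $P'$ changes $\alpha(\beta)$ by at most their total variation distance. Finite mixtures are dense in that distance, and Lipschitz bounds pass to pointwise limits. Also, a mixture with variance 1 is a mixture with variance $\sigma^2$ for every $\sigma<1$. We may therefore assume that $\sigma<1$ and that $f$ is a finite sum
$$f=\sum_x\pi_xf_x,\qquad f_x=\frac{dN(x,\sigma^2\mathrm{Id})}{d\gamma_n}.$$
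Then $f$ is a positive, real-analytic Schwartz function. Put $\rho^2=1-\sigma^2$.

Let $(B_t)_{0\le t\le1}$ be standard Brownian motion in $\mathbb R^n$, with filtration $(\mathcal F_t)$. We construct a random displacement that changes a given test quickly under $\gamma_n$, but changes every test slowly under every mixture component.

**Lemma 5.** Let $g:\mathbb R^n\to[a,1-a]$, with $a>0$, be smooth with bounded derivatives. There is a bounded $\mathcal F_1$-measurable random vector $H$ such that
$$\mathbb E[\nabla g(B_1)\cdot H]\ge\mathcal I(\mathbb Eg(B_1))-\mathbb E\,\mathcal I(g(B_1)).\tag{3}$$
Moreover, for every $x$ and every smooth $G:\mathbb R^n\to[0,1]$ with bounded derivatives,
$$\mathbb E[f_x(B_1)\,\nabla G(B_1)\cdot H]\le\sigma^{-1}\,\mathcal I\big(\mathbb E[f_x(B_1)G(B_1)]\big).\tag{4}$$

*Proof.* Let $M_t=\mathbb E[g(B_1)\mid\mathcal F_t]$ and $v_t=\mathbb E[\nabla g(B_1)\mid\mathcal F_t]$, so that $dM_t=v_t\cdot dB_t$. Define
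$$r_t=\exp\Big(-\frac12\int_0^t\frac{|v_\tau|^2}{\mathcal I(M_\tau)^2}\,d\tau\Big),\qquad u_t=\frac{r_tv_t}{\mathcal I(M_t)},\qquad H_t=\int_0^tu_\tau\,d\tau,$$
and set $H=H_1$. These processes are bounded and adapted. Since $d(r_t^2)=-|u_t|^2dt$, on every path
$$\int_0^1|u_t|^2dt\le1,\qquad |H|\le1.\tag{5}$$

Itô's formula and $\mathcal I''=-1/\mathcal I$ give
$$d\big(r_t\mathcal I(M_t)\big)=r_t\mathcal I'(M_t)\,dM_t-u_t\cdot v_t\,dt.$$
Hence
$$\mathbb E[\nabla g(B_1)\cdot H]=\mathbb E\int_0^1u_t\cdot v_t\,dt=\mathcal I(M_0)-\mathbb E[r_1\mathcal I(M_1)].$$
As $r_1\le1$, this proves (3).

For (4), let $\mathbb E_x$ denote expectation under Wiener measure weighted by $f_x(B_1)$. Put $c_t=1-\rho^2t$. A Gaussian integral gives
$$\nabla_y\log\mathbb Ef_x(y+B_{1-t})=\frac{x-\rho^2y}{c_t}.$$
By Girsanov's theorem,
$$\widetilde B_t=B_t-\int_0^t\frac{x-\rho^2B_\tau}{c_\tau}\,d\tau$$
is a Brownian motion under the weighted measure. Solving this linear equation yields
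$$B_1=x+\sigma^2\int_0^1\frac{d\widetilde B_t}{c_t}.$$
Consequently the martingale $\mathbb E_x[G(B_1)\mid\mathcal F_t]$ has differential
$$\frac{\sigma^2}{c_t}\,\mathbb E_x[\nabla G(B_1)\mid\mathcal F_t]\cdot d\widetilde B_t .$$
By the Itô isometry, every bounded adapted process $q$ satisfies
$$\mathbb E_x\Big[G(B_1)\int_0^1q_t\cdot d\widetilde B_t\Big]=\mathbb E_x\Big[\nabla G(B_1)\cdot\sigma^2\!\int_0^1\frac{q_t}{c_t}\,dt\Big].\tag{6}$$

Choose $q_t=u_t+\rho^2H_t/c_t$. Direct differentiation gives
$$\frac{q_t}{c_t}=\frac d{dt}\frac{H_t}{c_t},\qquad |q_t|^2=|u_t|^2+\frac d{dt}\frac{\rho^2|H_t|^2}{c_t}.$$
Since $c_1=\sigma^2$, the first identity shows that the right side of (6) equals $\mathbb E_x[\nabla G(B_1)\cdot H]$. The second identity and (5) show that
$$\int_0^1|q_t|^2dt\le1+\frac{\rho^2}{\sigma^2}=\frac1{\sigma^2}.$$

Take an independent standard normal variable $\xi$ and put
$$\Xi=\int_0^1q_t\cdot d\widetilde B_t+\Big(\sigma^{-2}-\int_0^1|q_t|^2dt\Big)^{1/2}\xi .$$
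The exponential martingale gives $\mathbb E_xe^{\theta\Xi}=e^{\theta^2/(2\sigma^2)}$ for all real $\theta$. So $\sigma\Xi$ is standard normal, and the left side of (6) equals $\mathbb E_x[G(B_1)\Xi]$.

Among $[0,1]$-valued variables of mean $p$, the expected product with a standard normal variable is largest for the indicator of its upper tail. That largest value is $\mathcal I(p)$. This proves (4). ∎

Now fix $0<\eta<\eta'$ and $0<a<1/2$. Let $\chi$ be smooth and nondecreasing, equal to 0 on $(-\infty,\eta]$ and to 1 on $[\eta',\infty)$. Apply Lemma 5 with
$$g=a+(1-2a)\chi(f),\qquad G=\int_\eta^{f}\frac\eta\tau\,\chi'(\tau)\,d\tau .$$
Then $0\le G\le1$ and $\eta\nabla g=(1-2a)f\nabla G$. Average (4) with the weights $\pi_x$ and use the concavity of $\mathcal I$. Together with (3), this gives
$$\eta\Big(\mathcal I\big(\textstyle\int g\,d\gamma_n\big)-\int\mathcal I(g)\,d\gamma_n\Big)\le\sigma^{-1}\,\mathcal I(\mathbb E_PG).$$

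As $a\downarrow0$ and $\eta'\downarrow\eta$, both $g$ and $G$ converge pointwise to $\mathbf 1_{\{f>\eta\}}$. Therefore
$$\eta\,\mathcal I\big(\gamma_n(f>\eta)\big)\le\sigma^{-1}\,\mathcal I\big(P(f>\eta)\big).$$

The level sets of the nonconstant analytic function $f$ are null. So every $\beta\in(0,1)$ equals $\gamma_n(f>\eta)$ for some $\eta>0$. For this $\eta$ we have $\alpha(\beta)=P(f>\eta)$, and $\alpha'(\beta)=\eta$ wherever the derivative exists. This is (2) with $S=1/\sigma$. ∎

## 4. Proof of Theorem 3(b)

We need two elementary inequalities:
$$\mathcal I(b)\ge\mathcal I(m)+\mathcal I'(m)(b-m)-\frac{(b-m)^2}{\mathcal I(m)}\qquad(0<m<1,\ 0\le b\le1),\tag{7}$$
$$p\sqrt{2\log(1/p)}\le2\,\mathcal I(p)\qquad(0<p\le1/2).\tag{8}$$

For (7), the Taylor remainder is $-\int_m^b(b-\tau)\mathcal I(\tau)^{-1}d\tau$. Concavity gives $\mathcal I(\tau)\ge\mathcal I(m)(b-\tau)/(b-m)$ for $\tau$ between $m$ and $b$, and (7) follows.

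For (8), write $p=\Phi(-y)$ and $r=\mathcal I(p)/p$, so that $r\ge y\ge0$. Then
$$2\log(1/p)=y^2+\log(2\pi r^2)\le(1+2\pi/e)r^2\le4r^2.$$

Fix $\eta>0$ and a set $A$ with $\{f>\eta\}\subseteq A\subseteq\{f\ge\eta\}$.

**Step 1: adapted weights.** Let $M_i=Q(A\mid y_1,\dots,y_i)$. Given the past $y_{<i}$, let $y_i^*$ be a letter minimizing $M_i(y_{<i},\cdot)$, and put
$$\Delta_i=M_{i-1}-M_i(y_{<i},y_i^*)\ge0.$$
Conditionally on the past, $M_i-M_i(y_{<i},y_i^*)$ is nonnegative with $Q$-mean $\Delta_i$. It is therefore at most $\Delta_i/w$. Thus the conditional variance of $M_i$ is at most $v_i^2$, where $v_i=\Delta_i/\sqrt w$.

Set $r_0=1$ and
$$\theta_i=\min\Big(1,\frac{v_i}{\mathcal I(M_{i-1})}\Big),\qquad u_i=r_{i-1}\theta_i,\qquad r_i=r_{i-1}\sqrt{1-\theta_i^2},$$
with $\theta_i=0$ if $M_{i-1}\in\{0,1\}$. These quantities depend only on $y_{<i}$, and $\sum_iu_i^2\le1$. We claim that
$$r_{i-1}\mathcal I(M_{i-1})-r_i\,\mathbb E_Q[\mathcal I(M_i)\mid y_{<i}]\le2u_iv_i .$$

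If $M_{i-1}\in\{0,1\}$, both sides vanish. If $\theta_i=1$, the left side is $r_{i-1}\mathcal I(M_{i-1})\le u_iv_i$. Otherwise (7) gives
$$\mathbb E_Q[\mathcal I(M_i)\mid y_{<i}]\ge(1-\theta_i^2)\,\mathcal I(M_{i-1}).$$
Also $r_i\ge(1-\theta_i^2)r_{i-1}$. The left side is then at most $2r_{i-1}\theta_i^2\mathcal I(M_{i-1})=2u_iv_i$, which proves the claim.

Take expectations, sum over $i$, and use $\mathcal I(M_n)=0$. This gives
$$\mathbb E_Q\sum_iu_i\Delta_i\ge\frac{\sqrt w}2\,\mathcal I(Q(A)).\tag{9}$$

**Step 2: overwriting a letter.** Let $y^{(i)}$ be $y$ with its $i$th letter replaced by $y_i^*$. Define
$$F(y)=\sum_iu_i\big(\mathbf 1_A(y)-\mathbf 1_A(y^{(i)})\big).$$
Then $F\ge0$ on $A$ and $F\le0$ off $A$, so $(f-\eta)F\ge0$ everywhere. Since $Q$ is a product measure,
$$\mathbb E_PF\ge\eta\,\mathbb E_QF=\eta\,\mathbb E_Q\sum_iu_i\Delta_i.\tag{10}$$

**Step 3: the mixture components.** Let $\nu=\bigotimes_i\nu_i$ be a component of $P$. By independence of the coordinates,
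$$\mathbb E_\nu F=\mathbb E_\nu[\mathbf 1_A\,\Xi],\qquad \Xi=\sum_iu_i\Big(1-\frac{\mathbf 1\{y_i=y_i^*\}}{\nu_i(y_i^*)}\Big).$$
The $i$th summand is a martingale difference under $\nu$. Given the past, it lies in an interval of length at most $u_i/w$. Hoeffding's lemma and $\sum u_i^2\le1$ give
$$\mathbb E_\nu e^{\theta\Xi}\le e^{\theta^2/(8w^2)}\qquad(\theta\in\mathbb R).$$

For an event $E$ of $\nu$-probability $p>0$, Jensen's inequality then gives $\theta\,\mathbb E_\nu[\Xi\mid E]\le\log(1/p)+\theta^2/(8w^2)$. Optimizing over $\theta$,
$$|\mathbb E_\nu[\mathbf 1_E\,\Xi]|\le\frac{p\sqrt{2\log(1/p)}}{2w}.$$
Since $\mathbb E_\nu\Xi=0$, we may take $E$ to be the less likely of $A$ and its complement. By (8), $\mathbb E_\nu F\le\mathcal I(\nu(A))/w$. Averaging over components and using concavity gives $\mathbb E_PF\le\mathcal I(P(A))/w$. With (9) and (10),
$$\eta\,\mathcal I(Q(A))\le2w^{-3/2}\,\mathcal I(P(A)).\tag{11}$$

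**Step 4: randomized tests.** The curve $\alpha$ is piecewise linear, with one piece of slope $\eta$ for each value $\eta$ of $f$. Append independent coordinates that, under both $P$ and $Q$, have the law of the first factor of $Q$. This changes neither $f$ nor the hypotheses.

Apply (11) to $A=\{f>\eta\}\cup(\{f=\eta\}\cap E)$, where $E$ depends only on the new coordinates. As their number grows, the points $(Q(A),P(A))$ become dense in the piece of slope $\eta$. Continuity gives (2). ∎

## 5. Converses

For channels (G) and (F), Theorem 3 applies to the output law of every input distribution. In particular it applies to the output law $P_{jm}$ for each key $j$ and message $m$, with $S$ as in Theorem 2.

**Proposition 6.** Consider any code with $\varepsilon\le\varepsilon_0<1$. For $1/(1-\varepsilon_0)<a<K/2$, put
$$z_a=\Phi^{-1}\Big(1-\varepsilon_0-\frac1a\Big),\qquad s_a=\frac{|\Phi^{-1}(a/K)|}{S},\qquad \mu=s_a\,\psi\Big(z_a-\frac{\log(aL)}{s_a}\Big).$$
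Then
$$\delta\ge\Phi\Big(z_a-\frac{\log(a^2L)}{s_a}\Big)-\frac1a,\qquad D\ge\mu-2\sqrt\mu .$$

*Proof.* We shrink each decoding region and give the warden the union.

Let $g_{jm}(y)$ be the probability that the decoder outputs $m$, given key $j$ and output $y$. Call $(j,m)$ *good* if $\mathbb E_Qg_{jm}\le a/K$. Since $\sum_mg_{jm}\le1$, at most a fraction $1/a$ of the pairs are not good.

Let $p_{jm}=\mathbb E_{P_{jm}}g_{jm}$ for good pairs, and $p_{jm}=0$ otherwise. The average of the $p_{jm}$ is at least $\Phi(z_a)$.

Fix $x\ge0$. Put $b=e^{-x}/(KL)$ and $c=(\log(aL)+x)/s_a$. Since $(\log\Phi)'(y)\ge|y|$ for $y<0$,
$$S\big(\Phi^{-1}(a/K)-\Phi^{-1}(b)\big)\le c.$$
By the slope bound, each pair has a test $t_{jm}$ with
$$\mathbb E_Qt_{jm}\le b,\qquad \mathbb E_{P_{jm}}t_{jm}\ge\Phi\big(\Phi^{-1}(p_{jm})-c\big).$$

The map $p\mapsto\Phi(\Phi^{-1}(p)-c)$ is increasing and convex, because its derivative is $e^{c\Phi^{-1}(p)-c^2/2}$. By Jensen's inequality, the test $t=\max_{j,m}t_{jm}$ satisfies
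$$\mathbb E_Qt\le e^{-x},\qquad \mathbb E_Pt\ge\Phi\Big(z_a-\frac{\log(aL)+x}{s_a}\Big).\tag{12}$$
Taking $x=\log a$ proves the bound on $\delta$.

Now let $f=dP/dQ$ and $0<\theta<1$. The test in (12) also satisfies
$$\mathbb E_Pt\le P(\log f>\theta x)+e^{-(1-\theta)x}.$$
Combine this with (12) and integrate over $x\ge0$:
$$\mu\le\frac{\mathbb E_P(\log f)_+}{\theta}+\frac1{1-\theta}\le\frac{D+1}\theta+\frac1{1-\theta}.$$
The last step uses $f\log(1/f)\le1$. If $\mu>1$, the choice $\theta=1-\mu^{-1/2}$ gives $D\ge\mu-2\sqrt\mu$. If $\mu\le1$, that bound is trivial. ∎

**Lower bounds in Theorems 1 and 2(a).** Take $a=k$. Then $z_a\to z$ and $s_a\sim s=\sqrt{2k}/S$, while $\log a=o(s)$. The lower bounds in Theorem 1(a) follow at once.

For Theorem 1(b), bounded $D$ forces bounded $\mu$. So $y=\log(kL)/s_a-z_a$ satisfies $\psi(-y)=O(k^{-1/2})$. Since $\log\psi(-y)\sim-y^2/2$ as $y\to\infty$, we get $y\ge(1-o(1))\sqrt{\log k}$. Hence $\ell\ge(1-o(1))s\sqrt{\log k}$.

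**Proof of Theorem 2(c).** The first claim is trivial if $\varepsilon\ge1-1/k$. Otherwise use Proposition 6 with $L=1$, $a=k$ and $\varepsilon_0=\varepsilon$, and note that $\Phi$ is Lipschitz.

For $K=2$, one of the two decoding tests has $Q$-mean at most $1/2$. Let $P_1$ be the output law of that message and $\alpha_1$ its Neyman–Pearson curve against $Q$. Then $\alpha_1(1/2)\ge1-2\varepsilon$.

Since $P_1\le2P$, we also have $\alpha_1(1/8)\le2(1/8+\delta)\le1/2$. As $|\Phi^{-1}(1/8)|<6/5$, the slope bound gives $1-2\varepsilon\le\Phi(6S/5)$. ∎

## 6. Achievability

Call a real sequence $\theta=\theta(k)$ *moderate* if $\theta=O(\sqrt{\log k/k})$.

**Lemma 7.** Let $s$ be a positive constant multiple of $\sqrt k$. Suppose that for every sequence $t\sim k$ there is a Markov chain $U-X-Y$, where $X\to Y$ is the $n$-fold channel, with $D(P_Y\|Q)\to0$. Suppose also that $\iota=\log(dP_{Y|U}/dP_Y)$ satisfies
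$$\log\mathbb Ee^{\theta(\iota-t)}=\frac{\theta^2s^2}2+o(1+\theta^2k)\quad\text{for every moderate }\theta.\tag{13}$$
Then the upper bounds of Theorem 1 hold with this $s$.

*Proof.* Draw $N=KL$ independent copies of $U$, one for each pair of key and message. The encoder samples $X$ from $P_{X|U}$ at the relevant copy. The receiver uses maximum-likelihood decoding.

With $\tau=\sqrt s$, the standard coding and soft-covering bounds [18] give
$$\begin{aligned}
\mathbb E\varepsilon&\le\Pr(\iota\le k+\tau)+e^{-\tau},\\
\mathbb E\delta&\le\Pr(\iota>\log N-\tau)+e^{-\tau/2}+o(1),\\
\mathbb ED&\le\mathbb E\log(1+e^\iota/N)+o(1).
\end{aligned}$$
The first is threshold decoding. The second follows by truncating the likelihood ratios at $Ne^{-\tau}$ and bounding a variance. The third is Jensen's inequality over the other $N-1$ codewords. The $o(1)$ terms account for replacing $P_Y$ by $Q$, using Pinsker's inequality and $\mathbb ED(P\|Q)=\mathbb ED(P\|P_Y)+D(P_Y\|Q)$.

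By (13), $(\iota-t)/s$ tends to a standard normal variable in law and in all moments.

For part (a), take $t=k+z's$ with $z'>z$. Using $\log(1+e^y)\le y_++\log2$, we obtain
$$\mathbb E\varepsilon\le\Phi(-z')+o(1),\qquad \mathbb E\delta\le\Phi(z'-\lambda)+o(1),\qquad \mathbb ED\le(\psi(z'-\lambda)+o(1))s.$$

Changing one codeword changes each of $\varepsilon$ and $\delta$ by at most $1/N$. By the Efron–Stein inequality, both are within $o(1)$ of their means on an event of probability $1-o(1)$. Since $D\ge0$, some codebook in this event has $D\le(1+o(1))\mathbb ED$. Let $z'$ decrease to $z$ sufficiently slowly.

For part (b), fix $c>0$ and put $x=\sqrt{(1+c)\log k}$. Take $t=k+s(\log k)^{1/4}$ and $L=\lceil e^{t-k+xs}\rceil$. Then $\mathbb E\varepsilon\to0$.

For $0<\theta\le1$ we have $\log(1+y)\le y^\theta/\theta$. Applying this and (13) with $\theta=x/s$ gives
$$\mathbb ED\le\frac sx\,e^{-x^2/2+o(\log k)}+o(1)=k^{-c/2+o(1)}+o(1).$$
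So some codebook has $\varepsilon+D\to0$. Let $c$ decrease to 0 sufficiently slowly. ∎

It remains to verify (13). Call a sequence of random variables $R$ *negligible* if $\log\mathbb Ee^{\theta R}\le o(1+\theta^2k)$ for every moderate $\theta$.

By Hölder's inequality, finite sums of negligible variables are negligible. Adding a negligible variable also preserves (13). For this, apply Hölder with an exponent close to 1 on the main term, once to add $R$ and once to subtract it.

A centered quadratic form $R$ in a standard Gaussian vector, with bounded eigenvalues, satisfies
$$\log\mathbb Ee^{\theta R}=(1+O(|\theta|))\,\frac{\theta^2\operatorname{Var}R}{2}\qquad(\theta\to0).\tag{14}$$
This follows by diagonalizing the form. In particular, such a form is negligible if its variance is $o(k)$.

### 6.1 Proof of Theorem 2(b)

Let $X$ be i.i.d. with law $P_X$, and let $U$ be its first $\lceil t/I_0\rceil$ letters. This number is at most $n$ for large $k$, and $P_Y=Q$.

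Now $\iota$ is a sum of i.i.d. variables whose moment generating function is finite near 0. Taylor expansion gives (13) with $s^2=kV/I_0$.

Finally, $V>0$. For (G), $V=1-\sigma^2$. For (F), a constant information density would force $I_0=0$, because all transition probabilities are positive. ∎

### 6.2 Upper bounds in Theorem 1 for $\sigma=1$

Let $G$ and $Z$ be independent standard Gaussian vectors. Take $U=X=aG$, where $\frac n2\log(1+a^2)=t$. Then $a^2\sim2k/n$, so $D(P_Y\|\gamma_n)\le na^4/4\to0$. Moreover,
$$\iota-t=\frac{a\langle G,Z\rangle}{1+a^2}+\frac{a^2(|G|^2-|Z|^2)}{2(1+a^2)}.$$
The two terms have variances $(2+o(1))k$ and $o(k)$. Thus (14) gives (13) with $s^2=2k$. ∎

### 6.3 Upper bounds in Theorem 1 for $\sigma<1$

A jointly Gaussian auxiliary variable would give variance about $2k$. We reach $2\sigma^2k$ by suppressing its fluctuation along the input.

Let $\xi,G,Z$ be independent standard Gaussian vectors in $\mathbb R^n$. Put $\rho^2=1-\sigma^2$, $e=\xi/|\xi|$, $g=\langle G,e\rangle$ and $\tau=1/k$. Define
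$$X=\rho\xi,\qquad Y=\rho\xi+\sigma Z,\qquad U=a\xi+G-(1-\tau)g\,e .$$
Then $U-X-Y$ is a Markov chain and $P_Y=\gamma_n$. Set
$$b=\frac{a\rho}{1+a^2},\qquad c^2=\frac{a^2\rho^2}{1+a^2},$$
and choose $a>0$ so that $-\frac n2\log(1-c^2)=t$. Since $k/n\to0$, this is possible for large $k$, and $b^2\sim c^2\sim a^2\rho^2\sim2k/n$.

Let $p$ be the joint density of $(U,Y)$. Let $\tilde p$ be the jointly Gaussian density obtained by replacing $\tau$ with 1. The information density $\tilde\iota$ of $\tilde p$ satisfies
$$\tilde\iota-t=\frac{2b\langle U,Y\rangle-c^2|Y|^2-b^2|U|^2}{2(1-c^2)}.\tag{15}$$
All expectations below are under $p$.

**The difference $\iota-\tilde\iota$ is negligible.** The density of $N(0,\tau^2)$ is at most $k$ times that of $N(0,1)$, so $p\le k\tilde p$. Hence
$$e^{\iota-\tilde\iota}=\frac{p(Y|U)}{\tilde p(Y|U)}\le k\,\frac{\tilde p(U)}{p(U)}.$$
This has mean at most $k$, while $e^{\tilde\iota-\iota}$ has mean at most 1. By Jensen's inequality, $\log\mathbb Ee^{\theta(\iota-\tilde\iota)}\le|\theta|\log k=o(1)$ for moderate $\theta$.

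**The variable $\tilde\iota$ satisfies (13).** Expand
$$\begin{aligned}
\langle U,Y\rangle&=\sigma\langle G,Z\rangle+a\rho|\xi|^2+a\sigma\langle\xi,Z\rangle+\rho\tau\langle G,\xi\rangle-\sigma(1-\tau)g\langle Z,e\rangle,\\
|U|^2&=|G|^2+a^2|\xi|^2+2a\tau\langle G,\xi\rangle-(1-\tau^2)g^2 .
\end{aligned}$$
Substitute these into (15) and center the squared norms. The multiples of $n$ cancel, since $2ba\rho-c^2-b^2(1+a^2)=0$. The main term is
$$\frac{\sigma b\,\langle G,Z\rangle}{1-c^2},$$
and its variance is $(2+o(1))\sigma^2k$. The remaining terms are:

* $|\xi|^2-n$, $|Y|^2-n$, $|G|^2-n$ and $\langle\xi,Z\rangle$, with coefficients $O(k/n)$;
* $\langle G,\xi\rangle$, with coefficient $O(b/k)$;
* $g^2$ and $g\langle Z,e\rangle$, with coefficients $o(1)$, where $g$ and $\langle Z,e\rangle$ are independent standard normal variables.

Each is a Gaussian quadratic form with bounded eigenvalues, mean $o(1)$ and variance $o(k)$, so each is negligible. Applying (14) to the main term gives (13) with $s=\sigma\sqrt{2k}$. This completes the proof of Theorem 1. ∎

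## 7. What remains open

Theorem 1 is exact. For finite channels, and for the Gaussian channel at a fixed positive rate, Theorem 2 determines the orders of growth but not the leading constants. Channels with zero transition probabilities are not covered, and the noiseless result of [1] shows that some hypothesis is necessary there. The codes of Section 6 are random and are not claimed to be efficient.

## References

[1] P. Schulte, R. A. Amjad, T. Wiegart, G. Kramer, *Invertible low-divergence coding*, arXiv:2010.10583.

[2] P. Schulte, B. C. Geiger, *Divergence scaling of fixed-length, binary-output, one-to-one distribution matching*, ISIT 2017; G. Kramer, *Divergence scaling for distribution matching*, arXiv:2105.00406.

[3] J. Hou, G. Kramer, *Effective secrecy: reliability, confusion and stealth*, ISIT 2014.

[4] P. H. Che, M. Bakshi, S. Jaggi, *Reliable deniable communication: hiding messages in noise*, ISIT 2013.

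[5] B. A. Bash, D. Goeckel, D. Towsley, *Limits of reliable communication with low probability of detection on AWGN channels*, IEEE J. Sel. Areas Commun., 2013; L. Wang, G. W. Wornell, L. Zheng, *Fundamental limits of communication with low probability of detection*, arXiv:1506.03236.

[6] M. R. Bloch, *Covert communication over noisy channels: a resolvability perspective*, arXiv:1503.08778.

[7] T. S. Han, S. Verdú, *Approximation theory of output statistics*, IEEE Trans. Inf. Theory, 1993.

[8] Y. Polyanskiy, S. Verdú, *Empirical distribution of good channel codes with nonvanishing error probability*, IEEE Trans. Inf. Theory, 2014.

[9] M. Talagrand, *A conjecture on convolution operators, and a non-Dunford–Pettis operator on $L^1$*, Israel J. Math., 1989.

[10] R. Eldan, J. R. Lee, *Regularization under diffusion and anticoncentration of the information content*, Duke Math. J. 167 (2018), 969–993.

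[11] J. Lehec, *Regularization in $L_1$ for the Ornstein–Uhlenbeck semigroup*, Ann. Fac. Sci. Toulouse Math., 2016.

[12] Y. Chen, *Talagrand's convolution conjecture up to log log via perturbed reverse heat*, arXiv:2511.19374.

[13] J. Lu, S. Guo, E. X. Fang, *Weak-type bounds for convolution on the Boolean hypercube*, arXiv:2608.15515.

[14] A. Shaposhnikov, *Some remarks on Talagrand's convolution conjecture*, arXiv:2609.11290.

[15] N. Gozlan, M. Madiman, C. Roberto, P.-M. Samson, *Deviation inequalities for convex functions motivated by the Talagrand conjecture*, arXiv:1706.08688.

[16] M. Capitaine, E. P. Hsu, M. Ledoux, *Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces*, Electron. Commun. Probab., 1997; F. Barthe, B. Maurey, *Some remarks on isoperimetry of Gaussian type*, Ann. Inst. H. Poincaré Probab. Statist., 2000.

[17] D. Lichtenstein, N. Linial, M. Saks, *Some extremal problems arising from discrete control processes*, Combinatorica, 1989.

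[18] C. E. Shannon, *Certain results in coding theory for noisy channels*, Inform. Control, 1957; M. Hayashi, *General nonasymptotic and asymptotic formulas in channel resolvability and identification capacity and their application to the wiretap channel*, IEEE Trans. Inf. Theory, 2006.
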